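\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Tor}{\mathcal{T}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Fr}{\mathcal{F}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\KL}{\mathcal{K}}
\newcommand{\Dr}{\mathcal{D}}
\newcommand{\Nr}{\mathcal{N}}
\newcommand{\Isp}{\mathcal{I}_{\mathrm{sp}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pv}{\mathrm{p.v.}}

\begin{document}

\title{Sum rules via interpolation: extension of the Killip--Simon theorem to infinitely many gaps}
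\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Killip--Simon theorem describes the spectral measures of Hilbert--Schmidt perturbations of the free Jacobi matrix. It has been extended to periodic matrices and to finite unions of intervals. We prove a theorem of this type, together with an exact sum rule with nonnegative terms, for every compact set that is homogeneous in the sense of Carleson. This includes Cantor sets of positive length, such as the spectra of noncritical Diophantine almost Mathieu operators. The Jacobi coefficients are compared in $\ell^2$ with a moving point of the isospectral torus, obtained by interpolating the ratio of two consecutive orthogonal polynomials at one point in each gap. We also show that the finite gap condition, a square summable distance to the torus, remains necessary, but that on a Cantor set it allows purely singular spectrum.
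\end{abstract}

\section{Introduction}

A compactly supported probability measure $\mu$ on $\R$ is determined by the recursion coefficients $a_n,b_n$ of its orthogonal polynomials. Sum rules compare these two descriptions. The model is the identity of Killip and Simon \cite{KS},
\begin{equation}\label{KSrule}
\KL(\mathrm{SC}\,|\,\mu)+\sum_{\lambda\in\supp\mu\setminus[-2,2]}\int_2^{|\lambda|}\sqrt{t^2-4}\,dt
=\sum_{n\ge1}\Big(\frac{b_n^2}{2}+a_n^2-1-\log a_n^2\Big),
\end{equation}
where $\KL$ is the relative entropy and $\mathrm{SC}$ is the semicircle law. All terms are nonnegative, so \eqref{KSrule} gives what Simon \cite{Simon} calls a \emph{gem}: an entropy condition and an eigenvalue condition together are equivalent to $\sum (a_n-1)^2+b_n^2<\infty$.

If $[-2,2]$ is replaced by a set $E$ with gaps, the free matrix is replaced by a family of almost periodic matrices, the isospectral torus. Damanik, Killip and Simon \cite{DKS} proved the gem for periodic spectra with all gaps open. Their coefficient condition is that the distance from the shifts of the Jacobi matrix to the torus is square summable. Two arbitrary intervals were treated in \cite{EPY}, and Yuditskii \cite{Yud} settled all finite unions of intervals. These proofs use a matrix version of \eqref{KSrule} whose block size is the number of intervals. An operator-valued version on $[-2,2]$ has appeared recently \cite{Inf}.

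Gamboa, Nagel and Rouault \cite{GNR16} interpreted both sides of \eqref{KSrule} as large deviation rate functions, which attaches a sum rule to an external potential. In \cite{GNR} they treated polynomial potentials in the multi-cut regime. There the coefficient side contains a bounded remainder and is not a sum of nonnegative terms. They also expect sum rules for potentials with logarithmic terms.

Sets with infinitely many gaps are typical for almost periodic operators. For homogeneous sets, the torus was constructed by Sodin and Yuditskii \cite{SY}. The Szeg\H o class \cite{PY,Chr}, convergence to the torus \cite{Rem} and Lieb--Thirring bounds \cite{CZ} have been studied since. To our knowledge, no theorem of Killip--Simon type was known for any set with infinitely many gaps.

Here we prove such a theorem for every homogeneous set (Theorem \ref{gem}). It follows from an exact sum rule with nonnegative terms (Theorem \ref{rule}), whose spectral side has the same form as in \cite{GNR}. The coefficient side has to be formulated differently from \cite{DKS,Yud}. Indeed, a square summable distance to the torus is still necessary (Theorem \ref{nec}), but on a Cantor set it does not imply the existence of any absolutely continuous spectrum (Theorem \ref{nogo}). One must specify the point of the torus with which the matrix is compared at step $n$. We fix a point $c_j$ in each gap, and take the unique element of the torus whose Weyl function agrees with $P_n/P_{n-1}$ at all the $c_j$. Here $P_n$ is the $n$-th monic orthogonal polynomial of $\mu$.

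This choice comes from a potential that is quadratic up to a logarithmic charge at each $c_j$. For this potential, the interaction between the two halves of a Jacobi matrix depends only on the values of their Weyl functions at the $c_j$. The past of the matrix can therefore be replaced, at each step, by the past of a point of the torus. The cost of the replacement is the corresponding term of the sum rule.

We follow the scheme of \cite{KS}, a step-by-step identity followed by semicontinuity, and use no large deviations. Auxiliary poles in the gaps are central in \cite{EPY,Yud}. Ratios of orthogonal polynomials at a singularity of the potential underlie the one-cut Laguerre and Hua--Pickrell sum rules of \cite{GNR16,GNR17}. The function theory that we need is from \cite{SY} and is recalled in the appendix.

\section{Notations and definitions}

\subsection{Tridiagonal representations}

Throughout, $\mu$ is a probability measure with compact, infinite support. Its monic orthogonal polynomials satisfy
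\[
P_{n+1}(x)=(x-b_{n+1})P_n(x)-a_n^2P_{n-1}(x),\qquad P_0=1,\quad P_{-1}=0 .
\]
Its Jacobi matrix $J$ acts by $(Jy)_n=a_{n-1}y_{n-1}+b_ny_n+a_ny_{n+1}$ for $n\ge1$, with $a_0=0$. We also use two-sided matrices, with bounded coefficients $a_n>0$, $b_n\in\R$, $n\in\Z$. The shift is given by $a_n(SJ)=a_{n+1}(J)$ and $b_n(SJ)=b_{n+1}(J)$. We list the coefficients as a single sequence of \emph{coordinates}
\[
r_{2n-1}=b_n,\qquad r_{2n}=a_n^2 .
\]

Let $J_{\le n}$ and $J_{>n}$ be the restrictions of $J$ to the indicated sites. The left and right Weyl functions are
\[
f_{2n}(z)=a_n^2\,(J_{\le n}-z)^{-1}_{n,n},\qquad g_{2n-1}(z)=a_n^2\,(J_{>n}-z)^{-1}_{n+1,n+1},
\]
together with $f_{2n-1}=z-b_n+f_{2n-2}$ and $g_{2n-2}=z-b_n+g_{2n-1}$. Thus $f_k$ depends only on $(r_i)_{i\le k}$, and $g_k$ only on $(r_i)_{i>k}$. Both $f_k$ and $-g_k$ solve the recursion
\begin{equation}\label{ric}
\zeta_{2n-1}=z-b_n+\zeta_{2n-2},\qquad \zeta_{2n}=-a_n^2/\zeta_{2n-1}.
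\end{equation}
With $G_{m,n}=(J-z)^{-1}_{m,n}$, we have $f_k+g_k=-1/G_{n,n}$ for $k\in\{2n-2,2n-1\}$. In the one-sided case,
\[
f_0=0,\qquad f_{2n-1}=\frac{P_n}{P_{n-1}},\qquad g_0=-\frac1{m_\mu},\quad\text{where } m_\mu(z)=\int\frac{d\mu(t)}{t-z}.
\]
A superscript indicates the matrix when needed. Values on $\R$ are boundary values from above.

\subsection{Homogeneous sets and the isospectral torus}

Let $E=[e^-,e^+]\setminus\bigcup_jI_j$ be a compact set, with finitely or infinitely many gaps $I_j=(e_j^-,e_j^+)$. We always assume that $E$ is \emph{homogeneous}: for some $\eta>0$,
\[
|E\cap(x-h,x+h)|\ge\eta h\qquad(x\in E,\ 0<h\le1).
\]
Examples are finite unions of intervals and the Cantor spectra of noncritical almost Mathieu operators with Diophantine frequency \cite{LYZZ}. Put $\Omega=\overline\C\setminus E$. We write $\Gr(z,w)$ for its Green function and $\omega_z$ for its harmonic measure, and set $\Gr(z)=\Gr(z,\infty)$ and $\omega=\omega_\infty$.

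The \emph{isospectral torus} $\Tor$ is the set of two-sided matrices with spectrum $E$ such that
\begin{equation}\label{refl}
g_k=-\overline{f_k}\quad\text{a.e. on }E
\end{equation}
for one, hence all, $k$. It is shift invariant and compact in the product topology. In particular, the $a_n$ are bounded below on $\Tor$.

\subsection{The reference measure}

For a sequence $\gamma=(\gamma_j)$ with $\gamma_j\in\overline{I_j}$, let
\[
Y_\gamma(z)=\sqrt{(z-e^-)(z-e^+)}\ \prod_j\frac{\sqrt{(z-e_j^-)(z-e_j^+)}}{z-\gamma_j},
\]
normalized by $Y_\gamma(z)\sim z$ at infinity. Fix $c=(c_j)$ with $c_j\in I_j$ and write $Y=Y_c$. By (H2) in the appendix, $Y$ is purely imaginary a.e. on $E$, and
\begin{equation}\label{Yrep}
Y(z)=z-\beta+2\alpha\int\frac{d\mu_c(t)}{t-z}+\sum_j\frac{\rho_j}{c_j-z},\qquad d\mu_c=\frac{|Y(x)|}{2\pi\alpha}\,1_E(x)\,dx .
\end{equation}
Here $\beta\in\R$, the $\rho_j>0$ are summable, and $\alpha>0$ makes $\mu_c$ a probability measure. We make one assumption on $c$.
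\begin{itemize}
\item[(A)] $Y$ is essentially bounded on $E$, and $\sup_j\rho_j/\dist(c_j,E)<\infty$.
\end{itemize}
If there are finitely many gaps, every $c$ satisfies (A). In general, (A) is preserved when finitely many $c_j$ are moved, and there is a canonical choice.

\begin{lem}\label{canon}
Let $c_j$ be the critical point of $\Gr$ in $I_j$. Then (A) holds, and $|Y|=1/(\pi\omega')$ on $E$, where $\omega'$ is the density of $\omega$.
\end{lem}

\begin{proof}
By (H1), $1/Y(z)=\int(z-t)^{-1}d\omega(t)$, which gives the formula. On $E$, the measure $\omega$ dominates the equilibrium measure of $[e^-,e^+]$, so $\omega'$ is bounded below. By homogeneity, $1/\rho_j=\int(t-c_j)^{-2}d\omega(t)\ge C^{-1}/\dist(c_j,E)$.
\end{proof}

For $x\in\R\setminus E$ define
\begin{equation}\label{defF}
\Fr_c(x)=\frac1\alpha\int_{e(x)}^xY(t)\,dt,\qquad \Fr_c(c_j)=\infty .
\end{equation}
Here $e(x)$ is the endpoint of $I_j$ on the same side of $c_j$ as $x$ if $x\in I_j$, and the nearer of $e^\pm$ otherwise. The function $\Fr_c$ is continuous with values in $(0,\infty]$. It tends to $0$ at the endpoints of each gap and at $e^\pm$, and it has a logarithmic singularity at each $c_j$.

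Formally, $\mu_c$ and $\Fr_c$ are the equilibrium measure and the effective potential of a potential $V$ with $\alpha V'(x)=x-\beta+\sum_j\rho_j/(c_j-x)$. We shall not use $V$ itself. Constants $C$ may depend on $E$ and $c$.

\section{Sum rules}

The \emph{state} of a Jacobi matrix at position $k$ is
\[
\theta_k=\big(f_k(c_j)\big)_j\in\mathbb P:=\prod_j(\R\cup\{\infty\}).
\]
It is defined for all one-sided matrices, and for two-sided matrices whose left half has essential spectrum in $E$. By \eqref{ric}, $\theta_k$ is a function of $\theta_{k-1}$ and $r_k$. The states are coordinates on the torus.

\begin{thm}\label{interp}
For each $k\in\Z$, the map $\theta_k:\Tor\to\mathbb P$ is a homeomorphism.
\end{thm}

We can thus define continuous functions $\mathsf a,\mathsf b$ on $\mathbb P$ by
\[
\mathsf a(\theta_{-1}(A))=a_0(A),\qquad \mathsf b(\theta_{-1}(A))=b_0(A)\qquad(A\in\Tor).
\]

\subsection{A general gem}

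\begin{thm}\label{gem}
Let $E$ be homogeneous and let $c$ satisfy (A). Let $d\mu=w\,dx+d\mu_s$ be a probability measure with compact, infinite support, and put $\vartheta_n=(P_n(c_j)/P_{n-1}(c_j))_j$. Then
\begin{equation}\label{coef}
\sum_{n\ge1}\big(a_n-\mathsf a(\vartheta_n)\big)^2+\big(b_n-\mathsf b(\vartheta_n)\big)^2<\infty
\end{equation}
if and only if
\begin{enumerate}
\item $\supp\mu$ has no accumulation point outside $E$,
\item $\sum_{\lambda\in\supp\mu\setminus E}\Fr_c(\lambda)<\infty$,
\item $\int_E\log w\,d\mu_c>-\infty$.
\end{enumerate}
\end{thm}

\begin{rem}
\begin{enumerate}
\item For the canonical choice of $c$, condition 3 reads
\[
\int_E\log w(x)\,\frac{dx}{\omega'(x)}>-\infty ,
\]
and $\alpha\Fr_c'=1/\Gr'$.
\item Suppose that there are finitely many gaps, and that no $c_j$ is an atom of $\mu$. Then conditions 2 and 3 become $\sum\dist(\lambda,E)^{3/2}<\infty$ and $\int_E\dist(x,\R\setminus E)^{1/2}\log w\,dx>-\infty$. These are the conditions of \cite{KS,DKS,Yud}.
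\item For $E=[-2,2]$ we have $\mathsf a=1$ and $\mathsf b=0$. For $E=\{x:|x^2-M-m|\le2\sqrt{Mm}\}$ with $M>m>0$ and $c_1=0$, the torus consists of matrices of period two. A direct computation shows that $\mathsf b(\theta)$ is the root of smaller modulus of $b^2+(\theta+M/\theta)b+M-m=0$, and that $\mathsf a(\theta)^2=M+\theta\,\mathsf b(\theta)$.
\item The reference point in \eqref{coef} moves with $J$. With infinitely many gaps, we do not claim that every Hilbert--Schmidt perturbation of a fixed element of $\Tor$ satisfies \eqref{coef}.
\end{enumerate}
\end{rem}

\subsection{The sum rule}

Let $\KL(\nu|\mu)=\int\log\frac{d\nu}{d\mu}\,d\nu$ if $\nu\ll\mu$, and $\KL(\nu|\mu)=\infty$ otherwise. The spectral side is
\[
\Isp(\mu)=\KL(\mu_c\,|\,\mu)+\sum_{\lambda\in\supp\mu\setminus E}\Fr_c(\lambda)\in[0,\infty].
\]
The sum is infinite if condition 1 fails. Since $\mu_c$ has a bounded density, $\Isp(\mu)$ is finite exactly when conditions 1--3 hold.

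For $k\ge0$, let $J^{(k)}$ be the element of $\Tor$ with $\theta_k(J^{(k)})=\theta_k(J)$. It depends only on $r_1,\dots,r_k$. Put
\[
u_k=r_k(J^{(k-1)}),\qquad v_k=r_k(J^{(k)}).
\]
So $u_k$ is the value of $r_k$ predicted by the earlier coordinates. Let $v_k(t)$ be the value taken by $v_k$ when $r_k$ is replaced by $t$. Write $d_kt=dt$ for odd $k$ and $d_kt=dt/t$ for even $k$, and set
\[
\Dr_k=\frac1\alpha\int_{u_k}^{r_k}\big(t-v_k(t)\big)\,d_kt .
\]

\begin{thm}\label{rule}
Let $E$ be homogeneous and let $c$ satisfy (A). For every $\mu$, all $\Dr_k$ are nonnegative and
\begin{equation}\label{sumrule}
\KL(\mu_c\,|\,\mu)+\sum_{\lambda\in\supp\mu\setminus E}\Fr_c(\lambda)=\sum_{k\ge1}\Dr_k ,
\end{equation}
where both sides may be infinite. For every $K$ there is $C=C(E,c,K)$ such that $|r_k|\le K$ implies
\begin{equation}\label{lower}
\Dr_k\ge C^{-1}\max\{(r_k-u_k)^2,(r_k-v_k)^2\}.
\end{equation}
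If in addition $k$ is odd or $r_k\ge1/K$, then
\begin{equation}\label{upper}
\Dr_k\le C\min\{(r_k-u_k)^2,(r_k-v_k)^2\}.
\end{equation}
\end{thm}

For $E=[-2,2]$ we have $\alpha=1$, $v_{2n-1}(t)=0$ and $v_{2n}(t)=1$, so \eqref{sumrule} is \eqref{KSrule}. As in that case, the measures in the gem are freely parametrized by $\ell^2$.

\begin{cor}\label{param}
The map $\mu\mapsto\big(b_n-u_{2n-1},\,\log(a_n^2/u_{2n})\big)_{n\ge1}$ is a bijection from $\{\Isp<\infty\}$ onto the real space $\ell^2\times\ell^2$.
\end{cor}

\subsection{The distance to the torus}

Following \cite{DKS}, let
\[
d_n(J,\Tor)=\inf_{A\in\Tor}\sum_{i\ge0}e^{-i}\big(|a_{n+i}-a_{n+i}(A)|+|b_{n+i}-b_{n+i}(A)|\big).
\]
For finite gap sets, the spectral conditions are equivalent to $\sum_nd_n(J,\Tor)^2<\infty$ \cite{DKS,Yud}. One implication holds on every homogeneous set.

\begin{thm}\label{nec}
If $\supp\mu\subset[-K,K]$, then $\sum_{n\ge1}d_n(J,\Tor)^2\le C(E,c,K)\,\Isp(\mu)$.
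\end{thm}

In particular, the distance is square summable whenever $\supp\mu=E$ and $\int_E\log w\,dx>-\infty$. The other implication fails on Cantor sets, whatever weight is used in condition 3.

\begin{thm}\label{nogo}
Let $E$ be homogeneous and nowhere dense. There is a Jacobi matrix with $\sum_nd_n(J,\Tor)^2<\infty$ whose spectral measure is purely singular.
\end{thm}

\section{Two-sided results}

For a two-sided matrix $H$ with essential spectrum in $E$, define its \emph{energy} by
\[
\En(H)=\int\log\frac1{\tau(f_k,g_k)}\,d\mu_c+\Sigma(f_k,g_k)\in[0,\infty],
\]
where
\[
\tau(f,g)=\frac{4\im f\,\im g}{|f+g|^2}=1-\Big|\frac{g+\overline f}{g+f}\Big|^2,\qquad
\Sigma(f,g)=\sum_{\substack{\lambda\in\R\setminus E\\ f(\lambda)=-g(\lambda)}}\Fr_c(\lambda).
\]
The equality $f(\lambda)=-g(\lambda)$ is understood in $\R\cup\{\infty\}$. For $(f_k,g_k)$ it says that $\lambda$ is an eigenvalue of $H$. By \eqref{ric}, $\tau(f_k,g_k)$ does not depend on $k$. Since it equals $4\im f_{2n-2}\,\im g_{2n-1}\,|G_{n,n}|^2$, it is also invariant under reflections of $\Z$. The energy vanishes on $\Tor$.

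\subsection{The exchange identity}

Write $[A,s,B]_k$ for the matrix with coordinates $r_i(A)$ for $i<k$, $s$ for $i=k$, and $r_i(B)$ for $i>k$. Let $p\circ q=p+q$ for odd $k$ and $p\circ q=pq$ for even $k$, and let $o$ be the neutral element. For even $k$ all such numbers are positive. The half-line matrices being glued are assumed to have essential spectrum in $E$. We omit the index $k$ when it is fixed.

\begin{thm}\label{exch}
Suppose that $[A,p,\,\cdot\,]$ and $[\tilde A,\tilde p,\,\cdot\,]$ have the same state $\theta_k$. Then, for all $q,\tilde q,B,\tilde B$,
\begin{multline*}
\En[A,p\circ q,B]+\En[\tilde A,\tilde p\circ\tilde q,\tilde B]\\
=\En[A,p\circ\tilde q,\tilde B]+\En[\tilde A,\tilde p\circ q,B]+\frac{(p-\tilde p)(q-\tilde q)}{\alpha}.
\end{multline*}
\end{thm}

The next two lemmas express both sides of the sum rule as energies.

\begin{lem}\label{half}
If $\mu$ satisfies condition 1, then $\Isp(\mu)=\En[J^{(0)},v_0,J]_0$.
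\end{lem}

\begin{lem}\label{step}
For $k\ge1$ we have $\Dr_k=\En[J^{(k-1)},r_k,J^{(k)}]_k$, and \eqref{lower} and \eqref{upper} hold.
\end{lem}

Theorem \ref{exch}, Theorem \ref{interp} and Lemma \ref{half} are proved, in this order, in Section \ref{sec:exch}. Lemma \ref{step} is proved in Section \ref{sec:step}.

\subsection{From the exchange identity to sum rules}

\begin{proof}[Proof of Theorem \ref{rule}]
In view of Lemma \ref{step}, only \eqref{sumrule} remains. Assume first that condition 1 holds, and put $\En_k=\En[J^{(k)},v_k,J]_k$. Note that $\En_{k-1}=\En[J^{(k-1)},r_k,J]_k$. The latter matrix has the same state as $J$ at $k-1$, hence also at $k$. We may therefore apply Theorem \ref{exch} with
\[
(A,p)=(J^{(k-1)},r_k),\quad(\tilde A,\tilde p)=(J^{(k)},v_k),\quad q=\tilde q=o,\quad B=J,\quad\tilde B=J^{(k)} .
\]
It gives $\En_{k-1}=\Dr_k+\En_k$. By Lemma \ref{half},
\begin{equation}\label{sbs}
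\Isp(\mu)=\Dr_1+\dots+\Dr_N+\En_N .
\end{equation}
Hence $\Isp(\mu)\ge\sum_k\Dr_k$. This inequality is trivial when condition 1 fails.

Now let $\mu$ be arbitrary. Let $\mu_N$ be the measure with coordinates $r_k(J)$ for $1\le k\le N$ and $r_k(J^{(N)})$ for $k>N$. It satisfies condition 1, it has the same $\Dr_1,\dots,\Dr_N$ as $\mu$, and its $\En_N$ is zero. By \eqref{sbs}, $\Isp(\mu_N)=\sum_{k\le N}\Dr_k$.

The coefficients of $\mu_N$ are uniformly bounded and converge to those of $\mu$, so $\mu_N\to\mu$ weakly. The relative entropy is weakly lower semicontinuous. So is the sum over the support, since any finite subset of $\supp\mu\setminus E$ is approximated by distinct points of $\supp\mu_N$. Thus $\Isp(\mu)\le\liminf\Isp(\mu_N)=\sum_k\Dr_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gem} and Corollary \ref{param}]
We have $\vartheta_n=\theta_{2n-1}(J)=\theta_{-1}(S^nJ^{(2n-1)})$. Therefore $\mathsf a(\vartheta_n)^2=u_{2n}$ and $\mathsf b(\vartheta_n)=v_{2n-1}$. Recall that $\mathsf a$ is bounded below. If $\Isp(\mu)<\infty$, then \eqref{sumrule} and \eqref{lower} give \eqref{coef}. Conversely, \eqref{coef} implies $\inf a_n>0$, so \eqref{upper} applies and $\Isp(\mu)<\infty$.

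The same argument shows that $\Isp(\mu)<\infty$ if and only if the sequence in the corollary is square summable. Since $u_k$ depends only on $r_1,\dots,r_{k-1}$, each element of $\ell^2\times\ell^2$ determines recursively a unique sequence $(r_k)$, and this sequence is bounded.
\end{proof}

\section{Proof of the exchange identity}\label{sec:exch}

\subsection{A trace formula for cross ratios}

Let $\Nr$ be the set of meromorphic functions $F$ on $\Omega$ with $F(\bar z)=\overline{F(z)}$ and $\im F\ge0$ in the upper half-plane.

\begin{lem}\label{trace}
Let $f,\tilde f,g,\tilde g\in\Nr$ with $f(c_j)=\tilde f(c_j)$ for all $j$, and let
\begin{equation}\label{cross}
X=\frac{(f+g)(\tilde f+\tilde g)}{(f+\tilde g)(\tilde f+g)}=1-\frac{(f-\tilde f)(g-\tilde g)}{(f+\tilde g)(\tilde f+g)} .
\end{equation}
Suppose that each of the four sums has a pole at infinity, and that $X=1-\kappa z^{-2}+O(z^{-3})$ there. Then $\log|X|\in L^1(\mu_c)$ and
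\[
\int\log|X|^2\,d\mu_c+\Sigma(f,g)+\Sigma(\tilde f,\tilde g)=\Sigma(f,\tilde g)+\Sigma(\tilde f,g)+\frac\kappa\alpha .
\]
\end{lem}

\begin{proof}
Define $L=\log X$ in the upper half-plane, using the principal logarithm of each of the four sums. On $\R$, the function $\xi=\pi^{-1}\im L$ is bounded and has compact support. Hence
\begin{equation}\label{Lrep}
L(z)=\int\frac{\xi(t)\,dt}{t-z},\qquad\int\xi\,dt=0,\qquad\int t\,\xi\,dt=\kappa .
\end{equation}
In particular $\log|X|\in L^2(\R)$, so it is $\mu_c$-integrable by (A).

If $f(c_j)$ equals $-g(c_j)$ or $-\tilde g(c_j)$ for some $j$, both sides of the claim are infinite. Assume that this does not occur. If $f(c_j)$ is finite, then $(f+g)/(\tilde f+g)$ and $(\tilde f+\tilde g)/(f+\tilde g)$ tend to $1$ at $c_j$. If it is infinite, then $(f+g)/(f+\tilde g)$ and $(\tilde f+\tilde g)/(\tilde f+g)$ do. In both cases,
\begin{equation}\label{atc}
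\xi=0\text{ near }c_j\qquad\text{and}\qquad L(c_j)=0 .
\end{equation}

We now integrate \eqref{Yrep} against $\xi$. To handle the infinitely many poles, we smooth them. Let $U_j$ be the open interval with center $c_j$ and radius $\dist(c_j,E)$. Let $\sigma_j$ be the uniform probability measure on $U_j$, and set
\[
h_j(x)=\frac1{c_j-x}-\pv\int\frac{d\sigma_j(t)}{t-x}.
\]
By scaling, $\int_{\R\setminus U_j}|h_j|$ is a finite absolute constant. By (A), the measure $\sigma=2\alpha\mu_c+\sum\rho_j\sigma_j$ has a bounded density. For a.e. $x$,
\[
\re Y(x)=x-\beta+\pv\int\frac{d\sigma(t)}{t-x}+\sum_j\rho_jh_j(x),
\]
because the Hilbert transform of $\sum_{j>N}\rho_j(\delta_{c_j}-\sigma_j)$ tends to $0$ in measure. So $Y_0=\re Y-\sum_j\rho_jh_j1_{U_j}$ is locally integrable. By \eqref{Lrep} and the antisymmetry of the Hilbert transform on $L^2$,
\begin{equation}\label{Y0}
\int\xi\,Y_0=\kappa-\int\log|X|\,d\sigma+\sum_j\rho_j\int_{\R\setminus U_j}\xi h_j .
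\end{equation}
By \eqref{atc}, $\int_\R\xi h_j=\int\log|X|\,d\sigma_j$. It follows that $\sum_j\rho_j\int_{U_j}\xi h_j$ converges absolutely. We add this series to \eqref{Y0} and use that $\re Y=0$ a.e. on $E$. The result is
\begin{equation}\label{gaps}
\sum_I\int_I\xi\,Y=\kappa-2\alpha\int\log|X|\,d\mu_c ,
\end{equation}
where $I$ runs over the components of $\R\setminus E$ and the sum converges absolutely.

On each $I$, the function $\xi$ is a step function with jump $-\ord_\lambda X$ at $\lambda$. We have $Y=\alpha\Fr_c'$, and $\xi\Fr_c$ vanishes near $c_j$ and tends to $0$ at the ends of $I$. Integration by parts gives
\[
\frac1\alpha\int_I\xi\,Y=\lim_{[s,t]\uparrow I}\ \sum_{\lambda\in[s,t]}\ord_\lambda X\cdot\Fr_c(\lambda),
\]
the sum being over zeros and poles. Finally,
\[
\ord_\lambda(f+g)=1_{\{f(\lambda)=-g(\lambda)\}}-1_{\{f(\lambda)=\infty\}}-1_{\{g(\lambda)=\infty\}} ,
\]
also at a common pole, since the two residues have the same sign. The terms coming from poles cancel in $\ord_\lambda X$. So the contribution of $I$ to $\Sigma(f,g)+\Sigma(\tilde f,\tilde g)$ equals its contribution to $\Sigma(f,\tilde g)+\Sigma(\tilde f,g)$ plus $\alpha^{-1}\int_I\xi Y$, as an identity in $[0,\infty]$. Sum over $I$ and use \eqref{gaps}.
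\end{proof}

\begin{proof}[Proof of Theorem \ref{exch}]
Let $f$ be the function $f_k$ of $[A,p,\,\cdot\,]$. Replacing $p$ by $p\circ q$ changes it to $f-q$ for odd $k$, and to $qf$ for even $k$. Accordingly, put $g=g_k^B-q$ or $g=g_k^B/q$, and define $\tilde f,\tilde g$ in the same way. The four energies can then be computed from the pairs $(f,g)$, $(\tilde f,\tilde g)$, $(f,\tilde g)$ and $(\tilde f,g)$.

For odd $k$, we have $f=z-p+O(1/z)$ and $g=-q+O(1/z)$. For even $k$, we have $f=-p/z+O(z^{-2})$ and $g=z/q+O(1)$. In both cases \eqref{cross} gives $\kappa=(p-\tilde p)(q-\tilde q)$. Moreover, a.e. on $E$,
\[
\tau(f,\tilde g)\,\tau(\tilde f,g)=|X|^2\,\tau(f,g)\,\tau(\tilde f,\tilde g).
\]
Take logarithms, integrate, and apply Lemma \ref{trace}.
\end{proof}

\subsection{Interpolation on the torus}

\begin{proof}[Proof of Theorem \ref{interp}]
By shift invariance and \eqref{ric}, it suffices to consider $k\in\{-2,-1\}$. The function $f_k$ then has the same finite poles as $f_{-1}$. We identify $\Tor$ with a product of circles as in (H2). Let $*_j$ be the point of the $j$-th circle at which $\gamma_j=c_j$ is a pole of $f_k$.

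\emph{Continuity.} The representing measure of $f_k$ depends weakly continuously on $A\in\Tor$, and its restriction to $I_j$ is at most an atom at $\gamma_j$. So $f_k(c_j)$ is finite and continuous where the $j$-th coordinate differs from $*_j$. Near $*_j$,
\[
f_k(c_j)=\frac{\rho}{\gamma_j-c_j}+O(1),
\]
where, by compactness, $\rho>0$ is bounded below and the error is bounded, uniformly in the other coordinates. Hence $\theta_k$ is continuous.

\emph{Surjectivity.} Fix $N$ and fix all coordinates beyond the $N$-th. Remove a short open arc around $*_j$ from each of the first $N$ circles. This leaves a cube on which the functions $f_k(c_j)$, $j\le N$, are real and continuous. The $j$-th function is very large on one of the two $j$-th faces and very negative on the other. By the Poincar\'e--Miranda theorem, any prescribed $N$ real values are attained if the arcs are short enough. So the range of $\theta_k$ is dense. It is compact, hence equal to $\mathbb P$.

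\emph{Injectivity.} Let $A,B\in\Tor$ have the same state. Theorem \ref{exch} with $q=\tilde q=o$ gives
\[
\En[A,r_k(A),B]+\En[B,r_k(B),A]=\En(A)+\En(B)=0 .
\]
Thus $\tau(f_k^A,g_k^B)=1$, so $g_k^B=-\overline{f_k^A}=g_k^A$ a.e. on $E$. By \eqref{refl}, also $f_k^A=f_k^B$ a.e. on $E$. Functions in $\Nr$ are determined by their boundary values on a set of positive measure, so $A=B$. Since $\Tor$ is compact, the proof is complete.
\end{proof}

\subsection{Recovering the spectral side}

\begin{proof}[Proof of Lemma \ref{half}]
Since $\theta_0(J^{(0)})=0$, every $c_j$ is a pole of the function $f_{-1}$ of $J^{(0)}$. By (H2), this matrix has $f_{-1}+g_{-1}=Y$, and $g_{-1}$ has no poles. By \eqref{refl}, $\im g_{-1}=|Y|/2$ on $E$. Hence $g_{-1}=\alpha m_{\mu_c}$, and the right half of $J^{(0)}$ has spectral measure $\mu_c$.

Apply Lemma \ref{trace} with
\[
f=f_0^{J^{(0)}},\qquad\tilde f=0,\qquad g=-1/m_\mu,\qquad\tilde g=g_0^{J^{(0)}}=-1/m_{\mu_c}.
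\]
Here $\kappa=0$ and $\Sigma(f,\tilde g)=\Sigma(\tilde f,\tilde g)=0$. We obtain
\[
\int\log|X|^2d\mu_c+\Sigma(f,g)=\sum_{\lambda\in\supp\mu\setminus E}\Fr_c(\lambda).
\]
Since $\tau(f,\tilde g)=1$, we have a.e. on $E$
\[
\frac1{\tau(f,g)}=|X|^2\,\frac{|g|^2\im\tilde g}{|\tilde g|^2\im g}=|X|^2\,\frac{\im m_{\mu_c}}{\im m_\mu}.
\]
The logarithm of the last quotient integrates to $\KL(\mu_c|\mu)$. The lemma follows.
\end{proof}

\section{Proof of the coefficient estimates}\label{sec:step}

This section proves Lemma \ref{step}. We fix $k$ and write $\|F\|_p=(\int|F|^pd\mu_c)^{1/p}$ for $p>0$.

\subsection{Proof of the lower bound}

Let $A,B\in\Tor$ be arbitrary and let $|s|\le K$. Put $H=[A,s,B]$, $u=r_k(A)$ and $v=r_k(B)$. We claim that
\begin{equation}\label{lb}
\En(H)\ge C^{-1}\max\{(s-u)^2,(s-v)^2\},\qquad C=C(E,c,K).
\end{equation}
Let $f=f_{k-1}^A=f_{k-1}^H$, $g=g_{k-1}^H$ and
\begin{equation}\label{defR}
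R=\frac{g-g_{k-1}^A}{g+f}.
\end{equation}
By \eqref{refl}, $\tau(f,g)=1-|R|^2$ on $E$, so
\begin{equation}\label{RL2}
\|R\|_2^2\le\En(H).
\end{equation}
At infinity, $R=-(s-u)z^{-i}+O(z^{-i-1})$, with $i=1$ for odd $k$ and $i=2$ for even $k$.

The function $g$ has the same poles as $g_{k-1}^B$. So each of $f$, $g$ and $g_{k-1}^A$ has at most one pole in each gap, and no finite pole outside $[e^-,e^+]$. Zeros and poles of $f+g$ interlace. Hence $R$ has at most four poles in each gap. It has at most two further poles, and these lie in $[-\|H\|,\|H\|]$. By (H1), the sum of $\Gr$ over all poles of $R$ is at most $C$.

Apply \eqref{PJ} to $R$ with exponent $2$, keep only the zero at infinity, and let $z\to\infty$. Since $\Gr(z)=\log|z|+O(1)$, we get $|s-u|\le C\|R\|_2$. With \eqref{RL2}, this is the first bound in \eqref{lb}. The second follows by the reflection $r_l\mapsto r_{2k-l}$, which preserves $\Tor$ and $\En$.

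\subsection{Proof of the upper bound}

Fix $A\in\Tor$ and $u=r_k(A)$. For each $s$, let $B_s\in\Tor$ have the same state $\theta_k$ as $[A,s,\,\cdot\,]$. Put
\[
v(s)=r_k(B_s),\qquad D(s)=\En[A,s,B_s].
\]
Apply Theorem \ref{exch} to the left halves $(A,s)$ and $(B_s,v(s))$, with $(q,B)=(o,B_s)$, $\tilde B=A$, and $\tilde q$ defined by $s\circ\tilde q=u$. The two matrices on the right-hand side are $A$ and $B_s$, which have energy zero. We discard the second energy on the left and obtain
\begin{equation}\label{ub}
D(s)\le\frac{(s-v(s))(o-\tilde q)}\alpha=\frac{(s-v(s))(s-u)}{\alpha}\cdot\begin{cases}1,&k\text{ odd},\\ 1/s,&k\text{ even}.\end{cases}
\end{equation}
Suppose that $|s|\le K$, and that $s\ge1/K$ if $k$ is even. Comparing \eqref{lb} with \eqref{ub}, we see that $|s-u|$ and $|s-v(s)|$ are comparable. Hence
\begin{equation}\label{ub2}
D(s)\le C\min\{(s-u)^2,(s-v(s))^2\}.
\end{equation}

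\subsection{The integral formula}

Apply Theorem \ref{exch} to the same left halves, now with right halves $(q,B_{s\circ q})$ and $(o,B_s)$. This gives
\[
D(s\circ q)=D(s)+\En[B_s,v(s)\circ q,B_{s\circ q}]+\frac{(s-v(s))(q-o)}\alpha .
\]
The matrices $[B_s,v(s)\circ q,\,\cdot\,]$ and $B_{s\circ q}$ have the same state. So \eqref{ub2}, with $B_s$ in place of $A$, shows that the middle term is $O((q-o)^2)$. Therefore $D$ is differentiable, and
\[
D'(s)\,ds=\alpha^{-1}(s-v(s))\,d_ks .
\]
The function $v$ is continuous by Theorem \ref{interp}, and $D(u)=0$ because $B_u=A$. For $A=J^{(k-1)}$ we conclude that $D(r_k)=\Dr_k$. Together with \eqref{lb} and \eqref{ub2}, this proves Lemma \ref{step}.\qed

\section{Proofs for the distance to the torus}

\subsection{Proof of Theorem \ref{nec}}

For $A,B\in\Tor$ put $\delta_n(A,B)=\|g_{2n-1}^A-g_{2n-1}^B\|_{1/2}$.

\begin{lem}\label{prop}
For $l\ge2n$ we have $|r_l(A)-r_l(B)|\le Ce^{(l-2n)/8}\delta_n(A,B)$.
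\end{lem}

\begin{proof}
We may take $n=0$, and write $\delta=\delta_0(A,B)$. For a matrix in $\Tor$, let $\nu$ be the representing measure of $g_{-1}$. Its orthonormal polynomials $p_i$ have leading coefficients $(a_0\cdots a_i)^{-1}$. For $i\ge0$ consider
\[
G_{i,0}=G_{0,0}\prod_{l=0}^{i-1}\frac{-g_{2l-1}}{a_l},\qquad y_i=G_{0,0}\prod_{l=0}^{i-1}\frac{f_{2l-1}}{a_l}.
\]
Both sequences solve the three-term recursion at the sites $i\ge1$. They agree at $i=0$, and $a_0(G_{1,0}-y_1)=1$. Hence
\[
y_{i+1}=G_{i+1,0}-p_i .
\]
So $y_i$ is holomorphic on $\C\setminus E$. At a pole of $g_{-1}$, both $y_0$ and $y_1$ vanish, and then all $y_i$ vanish. On $E$ we have $|y_i|=|G_{i,0}|$ by \eqref{refl}, so $\|y_i\|_{1/2}\le C$ by \eqref{Kol}.

For $l\in\{i,i+1\}$, the function $Q=(g_{-1}^B-g_{-1}^A)\,y_{l+1}^A\,y_{i+1}^B$ is therefore holomorphic on $\C\setminus E$. It has a pole of order at most $i+l$ at infinity, and $\|Q\|_{1/6}\le C\delta$ by H\"older's inequality. Fix a cycle $\Gamma$ around $E$ on which $\Gr\le1/8$. By \eqref{PJ}, $|Q|\le C\delta e^{i/4}$ on $\Gamma$.

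Since $G_{i+1,0}=O(z^{-i-2})$, the residue of $Q$ at infinity equals that of $(g_{-1}^B-g_{-1}^A)p_l^Ap_i^B$. Thus
\[
\Big|\int p_l^Ap_i^B\,d(\nu^B-\nu^A)\Big|\le C\delta e^{i/4}.
\]
Put $t_i=\prod_{m=0}^ia_m(B)/a_m(A)$. By orthogonality, the integral equals
\[
t_i-\frac1{t_i}\quad\text{for }l=i,\qquad\frac{t_i}{a_{i+1}(A)}\sum_{m=1}^{i+1}\big(b_m(B)-b_m(A)\big)\quad\text{for }l=i+1 .
\]
If $C\delta e^{i/4}\le1/2$, comparing the indices $i$ and $i-1$ gives the required bounds for $a_i$ and $b_{i+1}$. Otherwise these bounds hold because the coefficients are bounded on $\Tor$.
\end{proof}

\begin{lem}\label{shadow}
Let $J$ be a one-sided matrix, let $A_k\in\Tor$ for $k\ge0$, and put
\[
\varepsilon_k=|r_k(J)-r_k(A_{k-1})|+\delta_{\lceil k/2\rceil}(A_{k-1},A_k).
\]
Then $\sum_nd_n(J,\Tor)^2\le C\sum_{k\ge1}\varepsilon_k^2$.
\end{lem}

\begin{proof}
For $l\ge2n-1$, telescoping and Lemma \ref{prop} give
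\[
|r_l(J)-r_l(A_{2n-2})|\le C\sum_{k=2n-1}^le^{(l-k)/8}\varepsilon_k .
\]
Hence $d_n(J,\Tor)\le C\sum_{k\ge2n-1}e^{-(k-2n)/2}\varepsilon_k$. Apply Young's inequality.
\end{proof}

To prove Theorem \ref{nec}, take $A_k=J^{(k)}$. By the sum rule it suffices to show that $\varepsilon_k\le C\Dr_k^{1/2}$. For the first term of $\varepsilon_k$ this is \eqref{lower}. For the second, use \eqref{defR} with $A=J^{(k-1)}$, $B=J^{(k)}$ and $s=r_k$. By \eqref{RL2} and \eqref{Kol},
\[
\|g-g_{k-1}^A\|_{1/2}\le\|R\|_2\,\|f+g\|_{2/3}\le C\Dr_k^{1/2}.
\]
It remains to note that
\[
g_{2n-1}^B-g_{2n-1}^A=(g-g_{k-1}^A)+\begin{cases}r_k-u_k,&k=2n-1,\\(1-r_k/v_k)\,g_{k-1}^B,&k=2n,\end{cases}
\]
and to use \eqref{lower} and \eqref{Kol} once more.\qed

\subsection{Proof of Theorem \ref{nogo}}

We switch repeatedly between two points of the torus that differ only in one small gap. Each switch costs little in the distance $d_n$, but it reflects much more strongly at energies near that gap. The switches are placed far apart, as in Pearson's construction \cite{Pea}.

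For $A\in\Tor$ put $\Theta_n=\prod_{l=0}^{n-1}(-g_{2l-1}/f_{2l-1})$. By (H3), there is a sequence $n\to\infty$ along which $S^nA\to A$. We call its elements \emph{return times}. Note that $\omega$ is equivalent to Lebesgue measure on $E$.

\begin{lem}\label{return}
Along the return times there are constants $\epsilon_n$ of modulus one such that, in measure on $E$,
\[
g_{2n-1}\to g_{-1},\qquad f_{2n-1}\to f_{-1},\qquad\epsilon_n\Theta_n(x)\,e^{2\pi in\,\omega((x,\infty))}\to1 .
\]
\end{lem}

\begin{proof}
The function $g_{2n-1}$ is the function $g_{-1}$ of $S^nA$. The points $\gamma_j(S^nA)$ converge, so the arguments of the corresponding $Y_\gamma$ converge in $L^2$, and $|Y_\gamma|$ converges in measure. Thus the densities $|Y_\gamma|/2\pi$ of the representing measures of $g_{2n-1}$ converge in measure on $E$. Each atom of the measure of $g_{-1}$ is a limit of atoms, in position and in weight, and the total masses $a_n^2$ converge. By (H2) and Scheff\'e's lemma, after finitely many converging atoms are removed, the difference of the measures eventually has arbitrarily small total variation. The first limit follows from \eqref{Kol}, and the second from \eqref{refl}.

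Let $\phi_A(z)=\sum_j\pm\Gr(z,\gamma_j)$, with the sign $+$ if $\gamma_j$ is a pole of $g_{-1}$ and $-$ otherwise. The finite zeros of $g_{2l-1}$ are the poles of $g_{2l+1}$, and the zeros of $f_{2l-1}$ are the finite poles of $f_{2l+1}$. So (H4) and \eqref{refl} give
\[
\log|\Theta_n|+2n\Gr=\phi_A-\phi_{S^nA}.
\]
In the upper half-plane, the right-hand side is the Poisson integral of its boundary values. These tend to $0$ in $L^1(dx/(1+x^2))$. Indeed, each term of $\phi_{S^nA}$ converges, and its norm is $\pi\Gr(i,\gamma_j)\le C\max_{I_j}\Gr$, which is summable by (H1). By Kolmogorov's theorem, the conjugate functions tend to $0$ in measure, up to additive constants. On $E$ they equal $\arg\Theta_n+2\pi n\,\omega((x,\infty))$.
\end{proof}

\emph{Step 1: pieces.} The matrix $A^0=J^{(0)}$ does not depend on $J$. It has $\gamma=c$, and all $c_j$ are poles of $f_{-1}$. Let $A^j\in\Tor$ be obtained by transferring the pole $c_j$ to $g_{-1}$. Then
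\begin{equation}\label{flip}
g_{-1}^{A^j}-g_{-1}^{A^0}=f_{-1}^{A^0}-f_{-1}^{A^j}=\frac{\rho_j}{c_j-z},\qquad\text{so}\qquad\delta_0(A^0,A^j)\le C\rho_j .
\end{equation}
A \emph{piece} of $A$ is a string $r_0(A),\dots,r_{2n-1}(A)$, where $n$ is a return time of $A$.

For a.e. $x\in E$, the recursion \eqref{ric} along a piece is an automorphism of the upper half-plane. It sends $f_{-1}^A(x)$ to $f_{2n-1}^A(x)$. In the disc coordinate $W=(\zeta-f)/(\zeta-\overline f)$, centered at these two points respectively, it is the rotation by $\Theta_n(x)$. Passing to the next piece changes the center. For a passage between $A^0$ and $A^j$, Lemma \ref{return} and \eqref{flip} show that this change converges in measure, as $n\to\infty$, to a disc automorphism sending $0$ to a point $s$ with
\begin{equation}\label{ell}
-\log(1-|s|^2)=\ell_j(x):=\log\Big(1+\frac{\rho_j^2}{(x-c_j)^2|Y(x)|^2}\Big).
\end{equation}
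The value of $\delta$ at this junction converges to $\delta_0(A^0,A^j)$, since \eqref{Kol} gives uniform integrability.

\emph{Step 2: blocks.} Fix $N\ge1$. The set $E$ is nowhere dense and has no isolated points, so each of its points is a limit of distinct $c_j$. Hence there is a set of at most $CN$ indices $j$, with $\rho_j\le1/N$, such that each $x\in E$ is within $1/N$ of one of these $c_j$. For each such $j$, take $K_j=\lceil N^{-3/2}\rho_j^{-2}\rceil$ pairs consisting of a piece of $A^0$ and a piece of $A^j$. The $N$-\emph{block} is the concatenation of all these pairs. It will be followed by a piece of $A^0$. By (A),
\begin{equation}\label{block}
\sum_jK_j\rho_j^2\le CN^{-1/2},\qquad M(x):=2\sum_jK_j\ell_j(x)\ge C^{-1}N^{1/2}\quad\text{for a.e. }x\in E .
\end{equation}

Start the recursion at $\zeta=f_{-1}^{A^0}(x)$. Let $\Lambda(x)$ be the value of $-\log(1-|W|^2)$ at the end of the block, with $W$ centered again at $f_{-1}^{A^0}(x)$. Let the lengths of the pieces tend to infinity, together with the ratio of each length to the preceding one. The map $x\mapsto\omega((x,\infty))$ sends $\omega$ to Lebesgue measure on $[0,1]$. So, by Lemma \ref{return} and the Riemann--Lebesgue lemma, every nontrivial product of integer powers of the rotations tends to $0$ weakly against $L^1(\omega)$. Under $\omega$, the rotations therefore become independent, uniform, and independent of $x$.

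In the limit, given $x$, each piece acts by $W\mapsto(UW+s)/(1+\bar sUW)$ up to a rotation. Here $U$ is uniform on the circle and $s$ satisfies \eqref{ell}. The increment of $-\log(1-|W|^2)$ is
\[
\ell_j(x)+2\log|1+\bar sUW| .
\]
Given the past, the second term has mean zero and variance $2\sum_{m\ge1}|sW|^{2m}/m^2\le2\ell_j(x)$. So the limit of $\Lambda$ has conditional mean $M(x)$ and conditional variance at most $2M(x)$. By Chebyshev's inequality and \eqref{block}, we can fix the lengths so that
\begin{equation}\label{large}
\omega\{\Lambda\le C^{-1}N^{1/2}\}\le CN^{-1/2},
\end{equation}
and so that the sum of $\delta^2$ over the junctions of the block is at most $CN^{-1/2}$. The constants do not depend on $N$.

\emph{Step 3: conclusion.} Let $J$ consist of $b_1=0$ followed by the $N$-blocks for $N=4,4^2,4^3,\dots$. In Lemma \ref{shadow}, let $A_k$ be the suitably shifted element of $\Tor$ that supplies $r_{k+1}(J)$, with $A_0=A_1$. This gives $\sum_nd_n(J,\Tor)^2<\infty$. In particular, all right limits of $J$ lie in $\Tor$, so its essential spectrum is $E$ \cite{LS06}.

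By \eqref{large} and the Borel--Cantelli lemma, for a.e. $x\in E$ the successive blocks move the point $f_{-1}^{A^0}(x)$ by hyperbolic distances tending to infinity. So the norms of their unimodular transfer matrices tend to infinity.

We conclude by the argument of Last and Simon \cite{LS99}. Let $\nu$ be the minimum of the absolutely continuous parts of the spectral measures of $J$ and $J_{>1}$. It is equivalent to each of them. The entries of the transfer matrix $T_n$ from site $1$ to site $n$ are bounded linear combinations of the orthonormal polynomials of these two matrices. Hence $\int\|T_n\|^2d\nu\le C$, and so $\int\|T_nT_m^{-1}\|\,d\nu\le C$ for all $m,n$. Fatou's lemma gives $\nu=0$.\qed

\appendix
\section{Appendix: Preliminaries on homogeneous sets}

We use the following facts about a homogeneous compact set $E$. They are in \cite{SY}; see also \cite{Chr}, and \cite{PR} for the absence of singular parts.

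\begin{itemize}
\item[(H1)] The Green function extends continuously by $0$ to $E$, and $\sum_j\max_{I_j}\Gr<\infty$. The measure $\omega$ is absolutely continuous, and $\int(z-t)^{-1}d\omega(t)=1/Y_\gamma(z)$, where the $\gamma_j$ are the critical points of $\Gr$.

\item[(H2)] Every $Y_\gamma$ belongs to $\Nr$ and is purely imaginary a.e. on $E$. Its representing measure has no singular part on $E$. For $A\in\Tor$ we have $f_{-1}+g_{-1}=Y_\gamma$ for some $\gamma$, and each $\gamma_j\in I_j$ is a pole of exactly one of $f_{-1}$ and $g_{-1}$. These data define a point on the circle made of two copies of $\overline{I_j}$ glued at the endpoints. The resulting map from $\Tor$ to the product of these circles is a homeomorphism.

\item[(H3)] Every $A\in\Tor$ is almost periodic.

\item[(H4)] Let $F\in\Nr$ be nonconstant, with $\sum\Gr(q)<\infty$, the sum being over its finite poles. Then the lift of $F$ to the universal cover of $\Omega$ has bounded characteristic and no singular inner factor \cite[Theorem D]{SY}. That is, $\log|F|\in L^1(\omega)$ and
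\[
\log|F(z)|=\int\log|F|\,d\omega_z+\sum_{\text{poles }q}\Gr(z,q)-\sum_{\text{zeros }q}\Gr(z,q).
\]
\end{itemize}

By (H1), fact (H4) applies to every nonconstant $F\in\Nr$ with a bounded number of poles per gap, and then also to $-1/F$. Let $F\not\equiv0$ belong to the real algebra generated by such functions. Its lift is a function of the Smirnov class divided by a Blaschke product, so the formula in (H4) holds with $\le$. By Jensen's inequality, for every $p>0$,
\begin{equation}\label{PJ}
\log|F(z)|\le\log\|F\|_p+\frac{\KL(\omega_z|\mu_c)}p+\sum_{\text{poles }q}\Gr(z,q)-\sum_{\text{zeros }q}\Gr(z,q).
\end{equation}
Here $\KL(\omega_z|\mu_c)$ is bounded on compact subsets of $\Omega$, including neighborhoods of infinity. Indeed, $\log\omega'$ and $\log|Y|$ belong to $L^1(\omega)$ by (H1) and (H4), and $\omega_z$ is comparable to $\omega$ by Harnack's inequality.

Finally, $\mu_c$ has a bounded density and compact support. So Kolmogorov's weak type inequality gives, for every finite signed measure $\nu$ on $\R$ and $0<p<1$,
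\begin{equation}\label{Kol}
\Big\|\int\frac{d\nu(t)}{t-\cdot}\Big\|_p\le C_p\,|\nu|(\R).
\end{equation}

\end{document}
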